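\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\B{\mathbb{B}}
\def\Ec{\mathcal{E}}
\def\Om{\Omega}
\def\la{\lambda}
\def\al{\alpha}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\sm{\setminus}
\def\ls{\lesssim}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\modu}{mod}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}


\title[The optimal exponent in the PLY inequality]{The optimal exponent in the Pommerenke--Levin--Yoccoz inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a repelling fixed point, with multiplier $\la$ and combinatorial rotation number $p/q$, of a polynomial with connected Julia set. The Pommerenke--Levin--Yoccoz inequality places $\log\la$ within $O(1/q)$ of $2\pi ip/q$. We prove that the distance is at most $q^{-2+o(1)}$ for polynomials of any fixed degree, with no condition on $p$ or on the critical orbits. The exponent $2$ cannot be increased. There are two applications. A degree one polynomial-like restriction with $N$ external rays landing at its fixed point has modulus at most $N^{-2+o(1)}$. In every degree, the $p/q$-limbs of the main component of the Multibrot set have diameter at most $q^{-2+o(1)}$.
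\end{abstract}

\maketitle

\section{Introduction}

Standard facts about rays and hyperbolic metrics are collected in the Appendix (Section \ref{s:apx}). We write $P$ for a polynomial of degree $D\ge2$ whose filled Julia set $K_P$ is connected. The letter $C$ stands for positive constants that depend only on $D$, and $A\ls B$ means $A\le CB$. A \emph{disk} is a simply connected proper subdomain of $\C$. A disk $V$ carries the hyperbolic distance $d_V$ of curvature $-1$; lengths, balls and diameters ``in $V$'' refer to it.

\subsection{Rays and rotation numbers}

Let $\al$ be a repelling fixed point of $P$ with multiplier $\la$. Finitely many external rays land at $\al$, and there is at least one. They are permuted by $P$ as the points of an orbit are permuted by a rotation through $p/q$, where $p$ and $q$ are coprime. This fraction is the \emph{combinatorial rotation number} of $\al$. The rays single out a branch of $\log\la$ (see Section \ref{ss:torus}), and we set
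$$L=\log\la-2\pi i\,p/q .$$
The Pommerenke--Levin--Yoccoz (PLY) inequality \cite{Pom86,Lev91,Hub93,Pet93} gives
\begin{equation}\label{e:ply}
|L|^2\le\frac{2\log D}{q}\,\re L,\qquad\text{hence}\qquad |L|\le\frac{2\log D}{q}.
\end{equation}

\subsection{The multiplier of a fixed point}

\begin{thm}\label{t:eps}
For every $\eps>0$ there is $C_{D,\eps}$ such that $|L|\le C_{D,\eps}\,q^{-2+\eps}$ at every repelling fixed point of every degree $D$ polynomial with connected Julia set.
\end{thm}

For $q=1$ this is contained in \eqref{e:ply}. For $q\ge2$ it follows from a quantitative statement.

\begin{thm}\label{t:main}
If $q\ge2$, then
$$\left|\log\la-2\pi i\,\frac pq\right|\le\frac{\exp\big(C\sqrt{\log q}\,\big)}{q^2}.$$
\end{thm}

Both theorems apply to a point of period $n$, with $D^n$ in place of $D$.

\subsection{Further discussion}

Milnor \cite{Mil92} conjectured that the $p/q$-limb of the Mandelbrot set has size $O(1/q^2)$. Kapiamba \cite{Kap21} proved that the limb has size comparable to $1/q^2$, in the multiplier coordinate, when the continued fraction of $p/q$ has bounded length. His lower bound shows that the exponent in Theorem \ref{t:eps} cannot be increased, already for $D=2$. Other estimates in the quadratic family are due to Levin \cite{Lev09} and to Dudko, Lyubich and Selinger \cite{DLS}. For $D\ge3$ we know of no published bound of smaller order than \eqref{e:ply}.

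The arguments of \cite{Kap21} and \cite{DLS} rest on renormalization of maps with one critical point, and on barriers in a one-dimensional parameter space. Ours takes place in the dynamical plane of a single polynomial, whose critical orbits are arbitrary.

The starting point is the extremal length proof of \eqref{e:ply}, which Blokh, Oversteegen and Timorin \cite{BOT} extended to polynomial-like maps. That proof uses only the basin of infinity, where one period of a ray has conformal length of order $q$. We use the whole wedge between two adjacent rays, with the part of $K_P$ that it contains. The strategy of assuming that a conformal invariant is large, and deducing that it is much smaller, comes from the near-degenerate regime of Kahn and Lyubich \cite{KL09}. Dudko and Lyubich \cite{DL22} adapted it to rotational dynamics. We do not use their theorems. The gain here comes from an area count (Lemma \ref{l:area}).

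Three questions are left open. We do not remove the factor $\exp(C\sqrt{\log q})$. We do not improve the first inequality in \eqref{e:ply} for $L$ very close to the imaginary axis. Finally, we do not treat the polynomial-like restrictions of degree at least two considered in \cite{BOT}.

\subsection{Moduli of degree one restrictions}

For a polynomial-like restriction of degree one, the inequality of \cite{BOT} bounds the modulus by $(\log D)/(\pi N)$, where $N$ is the number of rays landing at its fixed point. Theorem \ref{t:eps} nearly squares this bound.

\begin{thm}\label{t:mod}
Let $P:U_1\to U_0$ be a polynomial-like restriction of degree one, and let $N$ external rays land at its fixed point. Then for every $\eps>0$
$$\modu(U_0\sm\overline U_1)\le C'_{D,\eps}\,N^{-2+\eps}.$$
\end{thm}

\subsection{Limbs in parameter spaces}

The Multibrot set is the connectedness locus of the family $z^D+c$. Apart from their roots, the $p/q$-limbs of its main component consist of parameters with a repelling fixed point of combinatorial rotation number $p/q$.

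\begin{thm}\label{t:limb}
Let $q\ge2$. Each $p/q$-limb of the main component of the degree $D$ Multibrot set has diameter at most $q^{-2}\exp(C\sqrt{\log q})$.
\end{thm}

\subsection{Plan of the paper}

Theorem \ref{t:main} is proved in Section \ref{s:proof}, and Theorems \ref{t:mod} and \ref{t:limb} in Section \ref{s:appl}. The lemmas of Section \ref{ss:hyp} in the Appendix are used throughout.

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

Put $Q=q^2|L|$ and $\Ec=\exp\sqrt{\log q}$. We must show that $Q\le\Ec^C$. We may assume that $Q$, and hence $q$, exceeds a large constant depending on $D$.

We will introduce a number $M$ that measures how far the rays are from the middle of a wedge, in the hyperbolic metric of that wedge. It satisfies $Q\ls M$. An area count produces paths of length about $M/\sqrt Q$, and these paths in turn bound $M$. The resulting inequality is possible only if $Q$ is small.

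\subsection{Sectors and tops}

Take $P$ monic. Let $\langle x,t\rangle$ be the point with B\"ottcher coordinate $\exp 2\pi(D^{-t}+ix)$. We call $t$ its \emph{depth}; thus $P\langle x,t\rangle=\langle Dx,t-1\rangle$. Let $\Om_T$ be the disk formed by $K_P$ and the points of depth greater than $T$.

Let $\Gamma$ be the union of $\al$ and one cycle of $q$ rays landing at $\al$. The components of $\C\sm\Gamma$ are the \emph{wedges}. Section \ref{ss:wedges} recalls the definitions of the arc of angles $I(W)$ of a wedge $W$, of its successor $W^+$, and of critical wedges. Let $n(W)$ be the least $n\ge0$ such that the $n$-th successor of $W$ is critical.

\begin{dfn}
The \emph{sector} of $W$ is the Jordan domain $W\cap\Om_{n(W)-1}$. It is \emph{critical} if $W$ is. Let $S$ be the sector of a critical wedge $W$.
\begin{itemize}
\item A \emph{subsector} of $S$ is a component $V\subset S$ of the $P$-preimage of the sector of some wedge $W'$. Its \emph{level} is $k=n(W')+1$. The map $P^k$ sends $V$ properly onto a critical sector, with degree at most $D$.
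\item The preimages of the angles of $\Gamma$ cut $I(W)$ into \emph{cells}. Each cell belongs to a subsector and is given the same level $k$. Its \emph{top} is $\langle x,k\rangle$, where $x$ is its midpoint.
\item The \emph{principal} subsector $Y(S)$ is the one adjacent to $\al$. It contains the tops of both end cells. Its level is denoted by $\nu(S)$.
\item The \emph{base point} of $S$ is $o=\langle x,0\rangle$, where $x$ is the midpoint of $I(W)=(x^-,x^+)$. The \emph{walls} of $S$ are the paths
$$y^\pm(t)=\langle x^\pm\mp D^{-t-2},\,t\rangle,\qquad t\ge0 .$$
\end{itemize}
\end{dfn}

The same letters $o$, $y^\pm$ are used in all critical sectors, and $d$ denotes the distance in the critical sector under consideration. The $P^k$-preimages of $o$ in a subsector of level $k$ are tops. The number $\nu(S)$ is the time from $W$ to the next critical wedge. So the numbers $\nu(S)$ add up to $q$, and no level exceeds the largest of them.

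A cell of level $k$ has length between $D^{-k-1}$ and $D^{-k}$. At most $D^2$ cells of $S$ have a given level. Every critical sector has a cell of level $1$, since multiplication by $D$ maps $I(W)$ onto the whole circle.

We use the following fact without comment. Take a segment along which $x$ or $t$ is constant, $t\ge0$ varies by at most $C$, and $x$ varies by at most $CD^{-t}$. If its angles stay at distance at least $D^{-t}/C$ from $x^\pm$, then its length in $S$ is $\ls1$. For example, the walls have bounded speed, and a top of level $k$ is within $Ck$ of $o$.

\begin{dfn}
Let $M$ be $\log q$ plus the maximum of $d(o,z)$, taken over all critical sectors, all their tops $z$, and all $z=y^\pm(t)$ with $t\le q$. Set
$$\Delta=M/\sqrt Q+\log q .$$
\end{dfn}

Clearly $M\ls q$ and $\Delta\le2M$. By Lemma \ref{l:lift}(3), for every point $z$ of a subsector of level $k$,
\begin{equation}\label{e:step}
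d(o,z)\le d(o,P^kz)+C+\max\{d(o,w): w\text{ is a top of level }k\}.
\end{equation}

\begin{lem}\label{l:wall}
Fix a critical sector, a sign, and $t\ge1$. Among the cells of level at most $t$, let $J$ be the nearest to $x^\pm$. Let $k$ be its level and $V$ its subsector. Let $k'>t$ be the least level of a cell between $x^\pm$ and $J$, with $k'=\infty$ if there is none. Then:
\begin{enumerate}
\item $J$ is the same for all $t\in[k,k')$, and its distance $\eta$ from $x^\pm$ is $\ls D^{-k'}$;
\item $y^\pm(t)$ is within $C$ of a point of $V$ that $P^k$ maps to $y^\pm(t-k)$;
\item if $k'<\infty$, then $y^\pm(k')$ is within $C$ of a top of level $k'$.
\end{enumerate}
\end{lem}

\begin{proof}
The cells between $x^\pm$ and $J$ have total length at most $D^2\sum_{j\ge k'}D^{-j}$. This gives (1) and (3). For (2) take the point $\langle x^\pm\mp(\eta+D^{-t-2}),t\rangle$.
\end{proof}

We call the passage from $y^\pm(t)$ to $y^\pm(t-k)$ a \emph{move}. It preserves the sign and may change the critical sector.

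\subsection{Invariant paths and cascades}

Call a proper holomorphic map between disks \emph{admissible} if its degree is at most $D^D$. Let $F:S'\to S$ be admissible with $S'\subset S$. A path $\ga$ in $S$ is \emph{invariant with period $b$} if $\ga(t+b)\in S'$ and $F\ga(t+b)=\ga(t)$. Its \emph{step} is $\sup_t\diam_S\ga[t,t+b]$.

A \emph{strip coordinate} is a conformal map $u+iv:S\to\{0<v<\pi\}$. The line $v=\pi/2$ is its \emph{axis}. It is a geodesic, and $u$ is the arc length position of the nearest point on it. A \emph{slab of size $R$} is a set $\{|u-u_0|<4R\}$. It is \emph{free} if it contains no critical values of $F$. Every slab of size $CR$ contains a free slab of size $R$.

\begin{lem}\label{l:slab}
Let $\Pi$ be a free slab of size $R>2r+18$. At most one branch $\phi$ of $F^{-1}$ on $\Pi$ has the following property: every vertical segment of $\Pi$ contains a point $z$ with $|u(\phi z)-u(z)|\le r$.
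\end{lem}

\begin{proof}
Take $u_0=0$, and suppose that there are two such branches $\phi_1,\phi_2$. Let $h_j$ be $u\circ\phi_j$, truncated to $[-4R,4R]$. The branches are univalent and have disjoint images. So the Dirichlet integrals of $h_1$ and $h_2$ add up to at most $8\pi R$.

Hence there are $u_+\in(3R,4R)$ and $u_-\in(-4R,-3R)$ such that $h_j$ oscillates by less than $9$ on the vertical segments $u=u_\pm$. Then $h_j$ changes by at least $u_+-u_--2r-18$ on every horizontal segment between them. Its Dirichlet integral is therefore at least $\pi(6R-4r-36)$. Adding over $j$ gives $R\le2r+18$.
\end{proof}

In particular, all crossings of $\Pi$ by invariant paths of step at most $r$ determine the same branch $\phi$, namely the one with $\phi\ga(t)=\ga(t+b)$.

\begin{lem}\label{l:return}
Let $\ga:[0,T]\to S$ be invariant with period $b\le T$ and step at most $r$, where $r\ge1+\log(T/b)$. If $d(\ga(0),\ga(T))\le r$, then $\diam\ga\ls r$.
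\end{lem}

\begin{proof}
Suppose that $\ga$ has a point very far from $\ga(0)$, and take the axis through these two points. We find a free slab $\Pi=\{|u|<4R\}$, with $R/r$ as large as we wish, that $\ga|_{[0,T-b]}$ crosses in both directions. Both crossings determine the same branch $\phi$. So there are two $\phi$-orbits $(z_i)$ and $(z_i')$ in $\Pi$, each with at most $T/b+1$ points and with steps at most $r$. The first goes from $u\le-4R+r$ to $u\ge4R-r$, and the second goes back.

Join consecutive points $z_i$ by geodesics. After the last $z_i$ with $u\le0$, this path crosses the region $2r\le u\le2r+1$. The path has length at most $re^r$, and the projection to the axis contracts by the factor $\cosh h$ at distance $h$ from the axis. So the path comes within $Cr$ of the center of $\Pi$ during this crossing. Thus some $z_i$ is within $Cr$ of the center, and $u>0$ at $z_i$ and at all later points. Likewise, some $z'_j$ is within $Cr$ of the center, and $u<0$ from then on.

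By Lemma \ref{l:lift}(2), $\phi$ is $(1+4e^{-R})$-Lipschitz on $\{|u|\le R\}$. By induction on $l\le e^r$, we get $d(z_{i+l},z'_{j+l})\le4Cr$. As the two points are on opposite sides of $u=0$, both stay in $\{|u|\le4Cr\}$. Then neither orbit can leave the middle of $\Pi$, a contradiction.
\end{proof}

\begin{dfn}
Fix a sign. A \emph{cascade} is a cycle of distinct critical sectors $S_1,\dots,S_s$, together with data $J_i,V_i,k_i,k_i'$ in $S_i$ as in Lemma \ref{l:wall}, such that $P^{k_i}(V_i)=S_{i+1}$ for all $i$ modulo $s$. Its \emph{period} is $b=\sum k_i$, and its \emph{length} is $T=\min k_i'$. We number the sectors so that $T=k_1'$.
\end{dfn}

The cells $J_i$ determine a component $S'\subset V_1$ of $P^{-b}(S_1)$, and $F=P^b:S'\to S_1$ is admissible. They also determine a branch $\xi\mapsto\eta+D^{-b}\xi$ of $F^{-1}$ on angles, where $\xi$ is the distance from $x^\pm$. By Lemma \ref{l:wall}(1), $\eta\ls D^{-T}$. So the fixed point $\xi_*$ of this branch is $\ls D^{-T}$. If $T$ exceeds a constant, the path
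$$\ga(t)=\langle x^\pm\mp(\xi_*+D^{-t-2}),\,t\rangle$$
lies in $S_1$, is invariant with period $b$, and satisfies $d(\ga(t),y^\pm(t))\ls1$ for $t\le T$.

If $T=\infty$, all the $V_i$ are principal, $b=q$, and $\ga=y^\pm$. This \emph{principal cascade} can be started at any critical sector, and its map $F$ is the same for both signs. In all other cases $T\le q$.

\begin{lem}\label{l:steps}
If $b\le T$, the step of $\ga|_{[0,T]}$ is $\ls1+\diam y^\pm[0,b]$. In particular, the walls have step $\ls M$ as invariant paths of period $q$.
\end{lem}

\begin{proof}
Let $X_i$ be the part of $\ga[0,T]$ with $ib\le t\le(i+1)b$. Let $\omega_i(z)$ be the harmonic measure in $S_1$, at $z$, of the part of the ray of angle $x^\pm$ with depths in $[ib,(i+1)b+1]$. Then $\sum_i\omega_i\le3$, and $\omega_i\ge c$ on $X_i$, where $c\in(0,1/2)$ depends only on $D$.

The set $\{\omega_i\ge c\}$ is convex. By Harnack's inequality, its distance from a point $z$ is at least $\log(c/\omega_i(z))$. Let $\sigma_i$ be the sum of the values of $\omega_i$ at the critical values of $F$. Apply Lemma \ref{l:lift}(2) if $\sigma_i\le c/3$, and Lemma \ref{l:lift}(1) otherwise. In both cases
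$$1+\diam X_{i+1}\le(1+C\sigma_i)(1+\diam X_i).$$
Since $\sum\sigma_i\ls1$, the lemma follows.
\end{proof}

\subsection{Short paths}

The first lemma below will supply short paths, and the second shows how to use them. Let $\rho_m$ be the hyperbolic metric of
$$\Om_{-2}\sm\{P^l(c): P'(c)=0,\ 1\le l\le m\}.$$

\begin{lem}\label{l:area}
The $\rho_m$-area of $\Om_{-1}$ is $\ls m$. If $i+n\le m$, then the length in $\Om_{i+n-2}$ of any $P^i$-lift of a path $\beta$ is at most the $\rho_m$-length of $P^n(\beta)$.
\end{lem}

\begin{proof}
The annulus $\Om_{-2}\sm\overline\Om_{-1}$ has modulus at least $2$. So we can map $\Om_{-2}$ conformally onto the unit disk in such a way that $\Om_{-1}$ goes into $\{|z|<1/2\}$. Let $X$ be the plane punctured at $\pm1$ and at the images of the removed points. It has hyperbolic area $\ls m$. Its metric dominates that of $\C\sm\{\pm1\}$, so $\{|z|<1/2\}$ is at a definite $X$-distance from the unit circle. Hence $\rho_m$ is at most a constant times the metric of $X$ on $\Om_{-1}$.

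For the second claim, $P^{i+n}$ is a covering over the domain of $\rho_m$, and the covering space lies in $\Om_{i+n-2}$. Apply the Schwarz lemma.
\end{proof}

\begin{lem}\label{l:block}
Let $w$ be a top of level $k$ in a critical sector $S$. For $z\in S$, let $u_w(z)\in[0,d(o,w)]$ be the position of the point of the geodesic segment $[o,w]$ nearest to $z$. If a path $\beta\subset S\cap\Om_{k-1}$ has length $\ell$ in $\Om_{k-1}$, then $u_w$ oscillates by $\ls1+\ell$ on $\beta$.
\end{lem}

\begin{proof}
Take the strip coordinate whose axis passes through $o$ and $w$, with $u(o)=0$. There is a path in $S\sm\Om_{k-1}$ from $o$ to a point within $C$ of $w$: follow the equipotential, and then the ray of $w$ down to depth $k-1$. So each vertical segment with $0<u<d(o,w)-C$ leaves $\Om_{k-1}$.

Let $\mathcal N$ be the $1$-neighborhood of $\beta$ in $\Om_{k-1}$. Its area is $\ls1+\ell$. If such a vertical segment meets $\beta$, then its part in $\mathcal N$ has length at least $1$ in $\Om_{k-1}$. By the Cauchy--Schwarz inequality, the corresponding values of $u$ have measure at most $\pi\,\mathrm{area}(\mathcal N)$.
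\end{proof}

\subsection{Near the fixed point}

We use the notation $\psi,\tau,\Lambda$ of Section \ref{ss:torus}, and put $\chi=\log|\la|$. From \eqref{e:torus} and $\chi\le|L|$ we get
\begin{equation}\label{e:Q}
Q\le2\tau,\qquad q\sqrt\chi\ge Q/\sqrt{2\tau}.
\end{equation}
In particular, $\tau$ is large.

Fix a critical sector $S$, and let $\Lambda$ be the map associated with its wedge. Put $E=\psi\circ\exp\Lambda$. Then $P^qE(\zeta+\tau)=E(\zeta)$, and $E$ is a conformal chart of $S$ near $\al$ for large $\re\zeta$. The map $E$ is defined up to a real translation of $\zeta$. The walls are the $E$-images of paths $\tilde y^\pm$ in the strip with $\tilde y^\pm(t+q)=\tilde y^\pm(t)+\tau$.

\begin{lem}\label{l:entrance}
We have $\tau\ls M$, and the paths $\tilde y^\pm$ stay within $CM$ of the axis of the strip. After a translation, $E$ maps $\{\re\zeta>0\}$ conformally onto a domain $Z\subset S$ such that $y^\pm(0)\notin Z$ and $d(o,E(1+i\pi/2))\ls M$. Moreover, $\overline Z\subset\Om_{-1}$, and $E$ maps the horizontal sides of the half-strip into the rays.
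\end{lem}

\begin{proof}
By reflection in the rays, the metrics of $S$ and of the strip are asymptotic near $\al$. So by Lemma \ref{l:steps}, the translation by $\tau$ moves each point of $\tilde y^\pm$ by $\ls M$. This gives the first two claims.

Take the strip coordinate on $S$ in which $\al$ is at $+\infty$, the midpoint of the equipotential side is at $-\infty$, and $u(o)=0$. Let $F$ be the map of the principal cascade. Choose a free slab in $\{u>C\}$ of size $R$ and with center $u_0\ls M$, where $R/M$ is large. Both walls cross it. By Lemmas \ref{l:steps} and \ref{l:slab}, they determine the same branch $\phi$.

By reflection, $u$ has bounded oscillation on the equipotential arc from $y^\pm(t)$ to the adjacent ray. So the slab contains such arcs on both sides. It follows that $\phi$ maps each of the two sides of the slab into the ray containing that side.

Thus $\phi\{u=u_0\}$ is a crosscut joining the two rays. With the tails of the rays it forms a Jordan curve, which $P^q$ maps homeomorphically onto the boundary of $\{u>u_0\}$. By the argument principle, $\phi$ extends to a conformal map of $\{u>u_0\}$ onto the inside of this curve.

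In the coordinate $e^{u_0-u-iv}$, the map $\phi$ extends by reflection to a univalent map of the unit disk. It fixes $0$ with multiplier $e^{-\tau}$. By the Koebe theorems and since $\tau$ is large, $\phi$ maps a disk of definite radius into itself. The Koenigs coordinate is univalent there, and it is a real multiple of $\exp(-E^{-1})$. Another application of the Koebe theorems gives $Z$.
\end{proof}

By \eqref{e:Q} we now have $Q\ls M$, and so $\sqrt M\ls\Delta$.

Define $g^j$ on $Z$ by $g^j(E(\zeta))=\psi(\la^{-j}e^{\Lambda(\zeta)})$, for $j\ge0$. This is a branch of $P^{-j}$. Its image misses $\Gamma$, so it lies in the sector of the $j$-th predecessor of the wedge of $S$. If that sector is critical and $j\ge1$, the image lies in its principal subsector.

\begin{prop}\label{p:hub}
There is a disk $\B\ni\al$, and in each critical sector $S$ there is a path $\beta_S\subset Z$ from a point $a=a_S$ to a point $a^*=a^*_S$, with the following properties.
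\begin{enumerate}
\item The branch $g$ of $P^{-1}$ that fixes $\al$ maps $\B$ conformally into itself. Every component of $P^{-1}(\B)$ other than $g(\B)$ lies in a critical sector.
\item We have $d(o,a)\ls M$ and $d(o,a^*)\ls M^2/Q$. The point $a^*$ lies in $\B$, the two meanings of $g^j(a^*)$ agree, and $d_\B(\al,g^j(a^*))\ls\log q$ for all $j\ge0$.
\item For $0\le i\le2q$, every $P^i$-lift of $\beta_S$ has length $\ls\Delta$ in $\Om_{q-1}$.
\end{enumerate}
\end{prop}

The points $g^j(a_S^*)$ will be called \emph{deep points}. Every sector contains one.

\begin{proof}
Fix $S$. The function $\re\Lambda(\zeta)+(q\chi/\tau)\re\zeta$ is harmonic and $\tau$-periodic. We claim that it differs from a constant $c_0$ by at most $\delta=C\sqrt{M\chi}$.

The Dirichlet integral of $\Lambda$ over one period is $2\pi\chi$. Apply Lemma \ref{l:la}(2) in a rectangle of length $4\tau$, and use Lemma \ref{l:entrance} and $q\chi\le q|L|\le\sqrt{2\tau\chi}$. This proves the claim on the axis and on the paths $\tilde y^\pm$. For large $t$, the function $\log\psi^{-1}$ is univalent on a B\"ottcher neighborhood of definite size of the arc from $y^\pm(t)$ to the ray. By the Koebe theorem it varies by $\ls\sqrt\chi$ along this arc. So the claim holds on the boundary of the strip, and everywhere by the maximum principle. We take $C$ so large that $\delta\ge q|L|\ge1/q$.

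Let $\log\varrho=c_0-2\delta$. Every $w$ with $0<|w|<\varrho$ equals $\la^{-j}e^{\Lambda(\zeta)}$, with $0\le j<q$ and $\zeta$ in the closed strip. By the claim, $\re\zeta>0$. Thus $\psi(w)\in\Om_{-1}$. If $\zeta$ is interior, then $\psi(w)=g^j(E(\zeta))$ lies in the corresponding wedge. Otherwise $w$ lies on the lift of a ray.

So $\psi$ is injective on $\{|w|<\varrho\}$, and the only points of this disk that go to $\Gamma$ are $0$ and the points of the lifted rays. Take the largest $\varrho$ over all critical sectors, and let $\B=\psi\{|w|<\varrho\}$. Since $P$ is injective on $\Gamma$, we have $\Gamma\cap P^{-1}(\B)\subset g(\B)$. Any other component of $P^{-1}(\B)$ thus misses $\Gamma$, lies in $\Om_0$, and contains a preimage of $\al$. This proves (1).

Put $\xi^*=2\tau+4\delta\tau/(q\chi)$. By \eqref{e:Q}, $\xi^*\ls M^2/Q$. We will take for $\beta_S$ the $E$-image of a segment $[2\tau,\xi^*]+iv$ with $|v-\pi/2|<1/2$. At its end $\re\Lambda\le c_0-3\delta$. So the distance from $\al$ to $a^*$ in $\B$ is at most $\log\coth(\delta/2)\ls\log q$. This proves (2).

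It remains to choose $v$. For $q<n\le2q$, the map $P^n$ sends $E\{\re\zeta>2\tau\}$ conformally onto $g^{2q-n}(Z)$. These $q$ sets are disjoint and lie in $\Om_{-1}$. By Lemma \ref{l:area}, one of them has $\rho_{4q}$-area $\ls1$. For this $n$, the Cauchy--Schwarz inequality gives $v$ such that $P^n(\beta_S)$ has $\rho_{4q}$-length $\ls\sqrt{\xi^*}\ls\Delta$. Now (3) follows from Lemma \ref{l:area}.
\end{proof}

\begin{lem}\label{l:visible}
If $P(z)$ is a deep point and $z\ne g(P(z))$, then $z$ lies in a critical sector and $d(o,z)\ls\Delta$.
\end{lem}

\begin{proof}
The component $U$ of $P^{-1}(\B)$ containing $z$ is not $g(\B)$. So it lies in a critical sector $S$. Let $N=\lceil M/\sqrt Q\,\rceil$. Then $N\le q$, as $M\ls q$ and $Q$ is large.

Choose $N$ wedges with $n(W)<N$. The sector of each is mapped by $P^{n(W)}$ conformally onto a critical sector, so it contains a deep point that goes to $a^*$. By Lemma \ref{l:lift}(3), each of these deep points has a preimage $z_j\in U$ with $d(z,z_j)\ls\log q$.

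The points $z_j$ lie in distinct subsectors $V_j$ of level at most $N$. Again by Lemma \ref{l:lift}(3), $V_j$ contains a top $w_j$ with $d_{V_j}(w_j,z_j)\ls M^2/Q$. Since $d(o,w_j)\ls N$, Lemma \ref{l:par} gives $d(o,z)\ls N+\log q+M^2/(QN)\ls\Delta$.
\end{proof}

\begin{lem}\label{l:neck}
Let $S$ be a critical sector, $Y=Y(S)$, $\nu=\nu(S)$ and $S^*=P^\nu(Y)$. Write $a=a_{S^*}$. There is $a'\in Y$ with
$$P^\nu(a')=a,\qquad a'\ne g^\nu(a),\qquad d_Y(a',g^\nu(a))\ls M .$$
There is also a path in $Y$ whose endpoints are within $1$ of $a'$ and $g^\nu(a)$ in $Y$, and whose $P^i$-lifts have length $\ls\Delta$ in $\Om_{i-1}$ for $0\le i\le D\nu$.
\end{lem}

\begin{proof}
Work first in $S^*$, with the map $F$ of the principal cascade and a wall $y=y^\pm$. By \eqref{e:step} and Lemma \ref{l:steps}, there is $r\ls M$ that bounds both the step of $y$ and the distance from $o$ to the points of $F^{-1}(o)$.

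Suppose that $\ell=d(o,y(t))>C_1r$, where $C_1$ is large. Let $\sigma:[0,\ell]\to S^*$ be the geodesic from $o$ to $y(t)$, and use a strip coordinate with $u(\sigma(s))=s$. Let $\tilde\sigma$ be any $F$-lift of $\sigma$ that ends at $y(t+q)$. Its endpoints are within $r$ of those of $\sigma$. So Lemma \ref{l:lift}(3) gives $|u(\tilde\sigma(s))-s|\le r+C$.

By Lemma \ref{l:slab}, all such lifts coincide over a free slab in $\{0<u<C_1r-1\}$. Two lifts of an arc that separate cannot meet again, by the maximum principle. Hence $\tilde\sigma(s)$ is not a critical point for any $s\ge C_1r-1$.

Let $\mathcal B$ be a closed ball about $o$ of radius at least $C_1r$. We conclude that the radial retraction of $y$ to $\mathcal B$ has a continuous $F$-lift, equal to $y(t+q)$ whenever $y(t)\in\mathcal B$.

Take the last $t$ with $\re\tilde y(t)=1$. By Lemma \ref{l:entrance}, $y(t)$ is joined to $a$ by a path in $Z$ of length $\ls M$. Also $g^q(y(t))=y(t+q)$. Choose $\mathcal B$ of radius $\ls M$ so that it contains these paths for both signs. Then $g^q(a)$, $y^-(q)$ and $y^+(q)$ lie in one component of $F^{-1}(\mathcal B)$.

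Apply $P^{q-\nu}$. The component of $P^{-\nu}(\mathcal B)$ in $Y$ that contains $g^\nu(a)$ also contains both points $y^\pm(\nu)$ of $S$. So it contains the tops of both end cells, and its degree over $\mathcal B$ is at least $2$. As $g^\nu(a)$ is a simple preimage of $a$, the component contains another preimage $a'$. Its diameter in $Y$ is $\ls M$ by Lemma \ref{l:lift}(1).

Finally, the sectors $P^n(Y)$, $1\le n\le\nu$, are disjoint and lie in $\Om_{-1}$. By Lemma \ref{l:area}, one of them has $\rho_{(D+1)\nu}$-area $\ls1$. The pullback of this metric to $Y$ has area $\ls1$ as well. Lemma \ref{l:la}(1) gives a path of length $\ls\sqrt M\ls\Delta$ in the pulled back metric. Apply Lemma \ref{l:area} to its lifts.
\end{proof}

\subsection{Distances to tops}

Let $\Theta(m)$ be $\Delta$ plus the largest distance from $o$ to a top of level less than $m$ in a principal subsector. If there are no such tops, then $\Theta(m)=\Delta$.

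\begin{prop}\label{p:tops}
If a top $w$ of level $k$ lies in a non-principal subsector $V$, then $d(o,w)\ls\Theta(k)$.
\end{prop}

\begin{proof}
A \emph{route} in a disk consists of an initial point, three paths called \emph{links}, and a final point. Its \emph{cost} is the sum of the distances across the four gaps between these five objects. By Lemma \ref{l:lift}(3), a route can be lifted under an admissible map, starting at any preimage of either end. The links lift to links, and the cost grows by at most $C$.

Let $S_0=P^k(V)$, and let $S_{i+1}=P^{\nu(S_i)}(Y(S_i))$. Let $j$ be the least index with $\nu=\nu(S_j)\ge k$. It exists, and $j\le D-2$.

Apply Lemma \ref{l:neck} to $S_j$, and write $\beta=\beta_{S_{j+1}}$. Let $\beta'$ be a $P^\nu$-lift of $\beta$ that starts at $a'$. It cannot meet $g^\nu(\beta)$, since $P^\nu$ is locally injective along $g^\nu(\beta)$. So its end is within $C\Delta$ of $o$, by Lemma \ref{l:visible}. We obtain a route in $S_j$ of cost $\ls\Delta$ from $o$ to the deep point $g^\nu(a^*)$. Its links are $\beta'$ reversed, the path of Lemma \ref{l:neck}, and $g^\nu(\beta)$.

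Suppose that $i<j$, and that we have a route in $S_{i+1}$ from $o$ to a deep point $z$. Lift it to $Y(S_i)$ so that it ends at the deep point $g^{\nu(S_i)}(z)$. The lift begins at a top of level $\nu(S_i)<k$. Replacing this top by $o$ adds at most $\Theta(k)$ to the cost. After $j$ such lifts we have a route in $S_0$, of cost $\ls\Theta(k)$, from $o$ to a deep point.

Lift this route to $V$, starting at $w$. It ends at a point $z\in V$ such that $P(z)$ is deep. Since $V$ is not principal, $z\ne g(P(z))$. So $d(o,z)\ls\Delta$.

The middle link is a $P^i$-lift of the path of Lemma \ref{l:neck}, with $k\le i\le Dk\le D\nu$. The other two links are $P^i$-lifts of $\beta$ with $i\le2q$. Hence all three have length $\ls\Delta$ in $\Om_{k-1}$.

The function $u_w$ of Lemma \ref{l:block} is $1$-Lipschitz, and it oscillates by $\ls\Delta$ on each link. Therefore $d(o,w)=u_w(w)\ls\Theta(k)$.
\end{proof}

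The tops in principal subsectors require the induction of Section \ref{ss:end}. To begin it, we need a bound at the end of a cascade that assumes nothing about the top located there.

\begin{lem}\label{l:end}
Consider a cascade with $C\le T<\infty$ and $b\le T$. Let $\Delta\le r\ls M$. Suppose that all tops of level at most $b$, and all points $y^\pm(t)$ with $t\le b$, are within $r$ of $o$. Then $d(o,\ga(T))\ls\sqrt{Mr}$.
\end{lem}

\begin{proof}
The step of $\ga|_{[0,T]}$ is $\ls r$ by Lemma \ref{l:steps}. Let $N=\lceil\sqrt{M/r}\,\rceil$. If $N>T/b$, the claim follows at once. So assume that $Nb\le T$.

By Lemma \ref{l:wall}(3), $\ga(T)$ is within $C$ of a top $w$ of level $T$. Its subsector $V$ is disjoint from $V_1$, and hence from the domain $S'$ of $F$. So the sets $F^{-j}(V)$, $j\ge0$, are pairwise disjoint.

Let $S^*=P^T(V)$. By Lemma \ref{l:lift}(3), there is a $P^T$-preimage $z\in V$ of $a_{S^*}$ with $d_V(w,z)\ls M$. If $V$ is principal, Lemma \ref{l:neck} allows us to take $z\ne g^T(a_{S^*})$. In either case, a lift $\beta'$ of $\beta_{S^*}$ that starts at $z$ ends within $C\Delta$ of $o$, by Lemma \ref{l:visible}.

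Put $w_0=w$. Since $F\ga(T)=\ga(T-b)$, Lemma \ref{l:lift}(3) gives points $w_j$ with $F(w_{j+1})=w_j$ and
$$d(w_{j+1},\ga(T))\le d(w_j,\ga(T-b))+C\le d(w_j,\ga(T))+Cr .$$
So $d(w_j,w)\ls Nr$ for $j<N$. Let $U_j$ be the component of $F^{-j}(V)$ containing $w_j$. Applying Lemma \ref{l:lift}(3) $j$ times, we find $z_j\in U_j$ with $F^j(z_j)=z$ and $d_{U_j}(w_j,z_j)\ls M+N$.

Take an $F^j$-lift of $\beta'$ that starts at $z_j$. By \eqref{e:step}, it ends within $CNr$ of $o$. It is a $P^{T+jb}$-lift of $\beta_{S^*}$, and $T+jb\le2q$. So it has length $\ls\Delta$ in $\Om_{T-1}$. Lemma \ref{l:block} now gives $u_w(z_j)\ls Nr$.

On the other hand, $u_w(w_j)\ge d(o,w)-CNr$. By Lemma \ref{l:par},
$$d(o,w)\ls Nr+M/N\ls\sqrt{Mr}.\qedhere$$
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}\label{ss:end}

Put $\theta=4^{-D}$.

\begin{prop}\label{p:walls}
Let $\Delta\le G\ls M$, and suppose that all tops of level less than $m$ are within $G$ of $o$. Then, for $t<m$ and $t\le q$,
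$$d(o,y^\pm(t))\le\Ec^C M\,(G/M)^\theta .$$
\end{prop}

\begin{proof}
Let $H(t)$ be $G$ plus the maximum of $d(o,y^\pm(t'))$ over $t'\le t$, both signs and all critical sectors. Then $H(t)\ls M$, and $H(t)\ls G$ for $t\le2$. Let $N=\lceil C_1\Ec\rceil$, with $C_1$ large. We claim that for $2<t<m$ one of the following holds:
\begin{enumerate}
\item[(i)] $H(t)\le H(t/2)+CNG$;
\item[(ii)] $H(t)\ls H(b)$ for some $b\le t/\Ec$;
\item[(iii)] $H(t)\ls\sqrt{M H(b)}$, where $b\le t/\Ec$ is the period of a cascade with all $k_i<m\le T$.
\end{enumerate}

Start at a wall point that realizes $H(t)$, and apply moves. By Lemma \ref{l:wall}(2) and \eqref{e:step}, each move decreases the distance to $o$ by at most $CG$. If the depth drops below $t/2$ within $N$ moves, then (i) holds.

Otherwise all these moves have $k\le t/2$ and are made at depths at least $t/2$. By Lemma \ref{l:wall}(1), the cell used in a move depends only on the critical sector. So within $D$ moves we enter a cascade, and we go around it at least $N/(2D)$ times. Its period satisfies $b\le Dt/N\le t/\Ec$, and its length satisfies $T>t/2\ge N$. Since $b<q$, we have $T\le q$.

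After at most $2D$ moves we are at a wall point of $S_1$ of depth less than $T$. It is within $C$ of $\ga[0,T]$. Thus $H(t)\ls G+\diam\ga[0,T]$. The step of $\ga|_{[0,T]}$ is $\ls H(b)$ by Lemma \ref{l:steps}, and $H(b)\ge\log q$.

If $T<m$, then $d(o,\ga(T))\ls G$ by Lemma \ref{l:wall}(3), and Lemma \ref{l:return} gives (ii). If $T\ge m$, then Lemmas \ref{l:end} and \ref{l:return} give (iii). The claim is proved.

Now iterate the claim until the argument of $H$ is at most $2$. Case (i) occurs at most $\log_2q$ times, and case (ii) at most $\sqrt{\log q}$ times. So any run of these two cases multiplies $H$ by at most $\Ec^C$.

A cascade in (iii) is determined by the sign and one of its sectors, because each of its cells satisfies $k_i<m\le k_i'$. The periods that occur in the iteration strictly decrease. Hence case (iii) occurs at most $2D$ times. Each time it replaces $H/M$ by its square root, up to a constant factor. The proposition follows.
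\end{proof}

Let $m_1<\dots<m_s$ be the distinct values of $\nu(S)$, so that $s\le D-1$. Put $m_{s+1}=q+1$ and $G_i=\Theta(m_i)$. Then $G_1=\Delta$ and $G_i\ls M$. By Proposition \ref{p:tops}, all tops of level less than $m_i$ are within $CG_i$ of $o$. So Proposition \ref{p:walls} applies with $m=m_i$ and $G=CG_i$.

Let $w$ be a top of level $m_i$. If $m_i=1$, then $d(o,w)\ls1$. Otherwise take the nearest cell of lower level, say of level $k$. The cells in between have total length $\ls D^{-m_i}$. So $w$ is within $C$ of a point that lies in the subsector of that cell and is mapped by $P^k$ to one of the points $y^\pm(m_i-k)$. By \eqref{e:step} and Proposition \ref{p:walls},
$$G_{i+1}/M\le\Ec^C\,(G_i/M)^\theta,\qquad 1\le i\le s .$$

For $m=q+1$, Propositions \ref{p:tops} and \ref{p:walls} bound all the distances in the definition of $M$. This gives $1\le\Ec^C(G_{s+1}/M)^\theta$. Combining these inequalities, we obtain $1\le\Ec^C(\Delta/M)^{\theta^{s+1}}$. Since $\theta$ and $s$ are bounded in terms of $D$,
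$$M\le\Ec^C\Delta=\Ec^C\big(M/\sqrt Q+\log q\big).$$
Either $\sqrt Q\le2\Ec^C$, or $M\le2\Ec^C\log q$. In the second case we use $Q\ls M$. In both cases $Q\le\Ec^C$, with a larger $C$. Theorem \ref{t:main} is proved. \qed

\section{Applications}\label{s:appl}

\subsection{Proof of Theorem \ref{t:mod}}

The fixed point $\al\in U_1$ is repelling, and the inverse branch $U_0\to U_1$ is linearizable on all of $U_0$. So $U_0\sm\overline U_1$ embeds in the torus $\C^*/\la^{\mathbb Z}$, in the homotopy class of a circle about $0$. By the length--area inequality,
$$2\pi\modu(U_0\sm\overline U_1)\le\log|\la|\le|L| .$$

It remains to check that $N\le(D-1)q$, and to apply Theorem \ref{t:eps}. If $q=1$, the rays are fixed, and there are only $D-1$ fixed angles. If $q\ge2$, the $N$ angles cut the circle into arcs that are permuted in cycles of length $q$. An arc shorter than $1/D$ is expanded by the factor $D$, and no arc has length exactly $1/D$. So every cycle contains an arc longer than $1/D$, and there are at most $D-1$ cycles. \qed

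\subsection{Proof of Theorem \ref{t:limb}}

A fixed point $\al$ of $z^D+c$ with multiplier $\la$ satisfies $\la=D\al^{D-1}$ and $c=\al-\al^D$. For $\la$ near the unit circle, these equations have $D-1$ local solutions $c(\la)$, each with bounded derivative.

By Theorem \ref{t:main}, for large $q$ the $p/q$-limbs are therefore covered by $D-1$ round disks of radius $q^{-2}\exp(C\sqrt{\log q})$. A limb is connected, so its diameter is at most the sum of their diameters. For bounded $q$ it suffices to increase $C$. \qed

\section{Appendix: background material}\label{s:apx}

\subsection{External rays and wedges}\label{ss:wedges}

For the landing of rays and the combinatorial rotation number, see \cite{Mil06,GM93}. Let $q\ge2$, and let $\Gamma$ consist of $\al$ and a cycle of $q$ rays landing at $\al$. Then $P$ maps $\Gamma$ homeomorphically onto itself.

The angles of the rays in a wedge $W$ form an open arc $I(W)$. The \emph{successor} $W^+$ is the wedge onto which $P$ maps the germ of $W$ at $\al$. Taking successors permutes the $q$ wedges cyclically.

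If $|I(W)|<1/D$, then $P$ maps $W$ conformally onto $W^+$, and $|I(W^+)|=D|I(W)|$. Otherwise $|I(W)|>1/D$, the wedge contains a critical point, and it is called \emph{critical} \cite{GM93}. There is at least one critical wedge, and there are at most $D-1$.

\subsection{The quotient torus}\label{ss:torus}

We follow \cite{Hub93,Pet93}. Let $\psi:\C\to\C$ satisfy $\psi(0)=\al$, $\psi'(0)=1$ and $\psi(\la w)=P(\psi(w))$. The rays of $\Gamma$ lift to $q$ disjoint curves from $0$ to $\infty$, each invariant under multiplication by $\la^q$. Along one period of such a curve, $\log w$ increases by $qL$. This determines the branch of $\log\la$.

The lifted rays project to one simple closed curve in the torus $\C^*/\la^{\mathbb Z}$. Its complement is an annulus, whose modulus we write as $\pi/\tau$. Each wedge corresponds to a region between two consecutive lifted rays. This region is the image of the strip $\{0<\im\zeta<\pi\}$ under a conformal map $\exp\Lambda$, where
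$$\Lambda(\zeta+\tau)=\Lambda(\zeta)-qL .$$
The Dirichlet integral of $\Lambda$ over one period is the area $2\pi\log|\la|$ of the torus. The Cauchy--Schwarz inequality on horizontal segments gives
\begin{equation}\label{e:torus}
q^2|L|^2\le2\tau\log|\la| .
\end{equation}

\subsection{Hyperbolic geometry}\label{ss:hyp}

For the Koebe theorems and harmonic measure, see \cite{Pom92}. Part (1) of the next lemma is a form of the bounded degree lemma of \cite{CJY}.

\begin{lem}\label{l:lift}
Let $F:V'\to V$ be a proper holomorphic map between disks, of degree at most $D^D$.
\begin{enumerate}
\item If $X\subset V$, then every connected subset of $F^{-1}(X)$ has diameter $\ls1+\diam_VX$ in $V'$.
\item If a convex set $X\subset V$ is at distance at least $s\ge1$ from the critical values, then every branch of $F^{-1}$ on $X$ is $(1+4e^{-s})$-Lipschitz.
\item The endpoints of any lift of a geodesic segment of length $\ell$ are at distance at most $\ell+C$ in $V'$.
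\end{enumerate}
\end{lem}

\begin{proof}
Given $z\in V'$ and $w\in V$, identify both disks with the unit disk so that $z=w=0$. Then $F$ is a Blaschke product, and $|F(0)|$ is the product of the moduli of its zeros. So some preimage of $w$ is within $d_V(F(z),w)+C$ of $z$. Hence $F^{-1}(X)$ is covered by $D^D$ balls of radius $\diam_VX+C$. This gives (1).

For (2), apply the Schwarz lemma in balls of radius $s$, and use $\coth(s/2)\le1+4e^{-s}$.

For (3), the points of the segment within $1$ of a critical value form boundedly many pieces of bounded length. They contribute at most $C$, by (1). On the rest integrate the bound in (2), noting that the integral of $e^{-d_V(\cdot,v)}$ along a geodesic is bounded for each critical value $v$.
\end{proof}

\begin{lem}\label{l:la}
Let $z,z'$ be points of a disk $V$ with $d_V(z,z')\le\ell$.
\begin{enumerate}
\item If a Borel conformal metric on $V$ has area $A$, then some path of length at most $\sqrt{A\ell}$ in this metric has its endpoints within $1$ of $z$ and $z'$.
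\item If $h$ is holomorphic on $V$, then $|h(z)-h(z')|^2\le\frac\ell\pi\iint_V|h'|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), put $z$ and $z'$ on the axis of a strip coordinate, and average over the horizontal segments with $|v-\pi/2|<1/2$. For (2), let $V$ be the unit disk and $z'=0$. Apply the Cauchy--Schwarz inequality to the Taylor series of $h$, and use $-\log(1-|z|^2)\le d_V(0,z)$.
\end{proof}

The last lemma is the parallel law for resistances, expressed in terms of hyperbolic distances.

\begin{lem}\label{l:par}
Let $u:V\to[0,\ell_0]$ be the position of the nearest point on a geodesic segment of length $\ell_0$ in a disk $V$. Let $V_1,\dots,V_N\subset V$ be disjoint disks. Suppose that $z_j,z_j'\in V_j$ satisfy
$$d_{V_j}(z_j,z_j')\le\ell,\qquad u(z_j)\le r,\qquad u(z_j')\ge\ell_0-r$$
for all $j$. Then $\ell_0\le4r+\ell/N+C$.
\end{lem}

\begin{proof}
Let $V$ be the unit disk, let the segment be $[0,\varrho]$, and put $h(z)=-\log(1-\varrho z)$. Since $|1-\varrho z|$ is comparable to $(1-\varrho)+|1-z|$, we have $|\re h-u|\le C$. The Dirichlet integral of $h$ is $-\pi\log(1-\varrho^2)\le\pi\ell_0$. So its integral over some $V_j$ is at most $\pi\ell_0/N$. By Lemma \ref{l:la}(2),
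$$\ell_0-2r-C\le\sqrt{\ell_0\ell/N}\le\ell_0/2+\ell/(2N).\qedhere$$
\end{proof}

\end{document}
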